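\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pbb}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Xbb}{\mathbb{X}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Fl}{\mathcal{F}l}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\Lrm}{\mathrm{L}}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\ch}{ch}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
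\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\title[Tautological classes and filtrations on Cherednik algebra modules]{Affine Springer fibers, tautological classes and filtrations on Cherednik algebra modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For coprime $m,n$, we prove that the integral cohomology of the homogeneous affine Springer fiber of slope $m/n$ for $\mathrm{SL}_n$, in any partial affine flag variety, is generated by Chern classes of tautological bundles. We deduce that the geometric and algebraic filtrations on the finite-dimensional simple module of the rational Cherednik algebra coincide. Together with results of Ma, this proves the conjecture of Gorsky--Oblomkov--Rasmussen--Shende that their three filtrations agree. Oblomkov and Yun had treated the spherical part of the module. The proof turns affine flags into equivariant sheaves on the projective plane.
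\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $m\geq1$ and $n\geq2$ be coprime, and put $\delta=(m-1)(n-1)/2$. The rational Cherednik algebra $\Hrm_{m/n}$ of $S_n$ has a unique finite-dimensional simple module $\Lrm_{m/n}$ \cite{BEG}. In order to recover the Khovanov--Rozansky homology of the $(m,n)$ torus knot from this module, Gorsky, Oblomkov, Rasmussen and Shende \cite{GORS} introduced three filtrations on it:
\begin{enumerate}
\item The \emph{algebraic} filtration, built from the powers of the ideal generated by symmetric polynomials of positive degree.
\item The \emph{inductive} filtration, built from the shift functors and the symmetry $m\leftrightarrow n$.
\item The \emph{geometric} filtration, built from the perverse filtration and the cohomological degree on the homogeneous affine Springer fiber of slope $m/n$.
\end{enumerate}

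They conjectured that the three coincide. Ma proved that (1) and (2) agree \cite{Ma1}, identified both with a Hodge filtration, and computed the bigraded character \cite{Ma2}. As for (3), Oblomkov and Yun determined the rational cohomology ring of the compactified Jacobian of $x^m=y^n$ with its perverse filtration \cite{OY2}. This compares (1) and (3) on the $S_n$-invariant part of $\Lrm_{m/n}$. For $m=n+1$, Carlsson and Oblomkov \cite{CO} studied the fiber in the full affine flag variety by means of diagonal coinvariants. To our knowledge, the comparison on the whole module has remained open for general $m$. We prove it here, which gives the following.

\begin{thm}[Informal version of Theorem \ref{thm:comparison} and Corollary \ref{cor:gors}]\label{thm:intro}
The filtrations \textup{(1)--(3)} on $\Lrm_{m/n}$ coincide for all coprime $m,n$.
\end{thm}

Ma's work is needed only to include (2) in this statement. Our proof that (1) equals (3) uses neither Hodge modules nor the shuffle theorem.

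\subsection{Tautological classes on affine Springer fibers}

Let $\Fl^\iota$ be a partial affine flag variety for $\mathrm{SL}_n$, and let $\Fl^\iota_\gamma\subset\Fl^\iota$ be the homogeneous affine Springer fiber of slope $m/n$. Its points are chains of lattices. The quotients of these lattices by a fixed small lattice form the \emph{tautological bundles}.

\begin{thm}[= Theorem \ref{thm:generation}]\label{thm:generation-intro}
The ring $H^*(\Fl^\iota_\gamma,\Z)$ is generated by the Chern classes of the tautological bundles. In particular, the restriction map $H^*(\Fl^\iota,\Z)\to H^*(\Fl^\iota_\gamma,\Z)$ is surjective.
\end{thm}

The case of the affine Grassmannian with rational coefficients is due to \cite{OY2}. The idea of obtaining generators from a Chern class of an Ext complex goes back to Ellingsrud--Str\o mme \cite{ES} and Beauville \cite{Bea}. It was developed by Markman \cite{Mar1,Mar2}, and appears in related settings in \cite{OY2,MN}. We apply it directly on the singular variety $\Fl^\iota_\gamma$, one cell at a time. An affine flag determines a $(\mu_n\times\mu_m)$-equivariant sheaf on $mn$ concurrent lines in $\Pbb^2$. To each cell we attach a complete family of equivariant sheaves, and we integrate the Ext class over this family. The resulting tautological classes pair unitriangularly with the cells.

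\subsection{The perverse filtration and the rational Cherednik algebra}

The module $\Lrm_{m/n}$ is a graded quotient of the ring $A=\C[x_1,\dots,x_n]/(x_1+\dots+x_n)$. Let $\fa\subset A$ be the ideal generated by symmetric polynomials of positive degree. Write $\Fl_\gamma$ for the fiber in the full affine flag variety, and $P$ for the perverse filtration of \cite{OY1}. The equality of (1) and (3) takes the following concrete form.

\begin{thm}[= Corollary \ref{cor:ring}]\label{thm:ring-intro}
There is an isomorphism of rings
\[
\gr^PH^*(\Fl_\gamma,\C)\cong\bigoplus_{r\geq0}\fa^r\Lrm_{m/n}/\fa^{r+1}\Lrm_{m/n},
\]
which takes $\gr^P_dH^{2j}$ to the part of polynomial degree $d$ in the summand $r=d-j$.
\end{thm}

This does not follow formally from Theorem \ref{thm:generation-intro}, because the relations among tautological classes are not homogeneous for the perverse degree. We deal with this by constructing an Euler operator which splits $P$ and respects the filtration by cohomological degree.

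\subsection{Organization of the paper}

Part 1 proves Theorem \ref{thm:generation-intro}. We review the affine paving in \S\ref{sec:asf}, construct the two families of sheaves in \S\ref{sec:sheaves}, and compute the pairing in \S\ref{sec:dual}. Part 2 proves Theorems \ref{thm:intro} and \ref{thm:ring-intro}. We describe the equivariant cohomology by polynomials in \S\ref{sec:equivariant}, construct the Euler operator in \S\ref{sec:euler}, and compare the filtrations in \S\ref{sec:comparison}.

\part{Geometric side}

\section{Homogeneous affine Springer fibers}\label{sec:asf}

\subsection{Chains of lattices}

Put $K=\C(\!(\varpi)\!)$ and $t=\varpi^n$, so that $K$ has dimension $n$ over $\C(\!(t)\!)$. Write
\[
K_{\geq i}=\varpi^i\C[\![\varpi]\!],\qquad K_{\leq i}=\varpi^i\C[\varpi^{-1}].
\]
A \emph{lattice} is a finitely generated $\C[\![t]\!]$-submodule $\Lambda$ which spans $K$. Its index is $\ind\Lambda=i-\dim(\Lambda/K_{\geq i})$ for $i\gg0$.

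Fix a weakly increasing function $\iota\colon\Z\to\Z$ with $\iota(a+n)=\iota(a)+n$. The partial affine flag variety $\Fl^\iota$ parametrizes chains of lattices $\Lambda=(\Lambda_a)_{a\in\Z}$ with
\[
\Lambda_a\supset\Lambda_{a+1},\qquad \Lambda_{a+n}=t\Lambda_a,\qquad \ind\Lambda_a=\iota(a).
\]
The choice $\iota(a)=a$ gives the full affine flag variety, and $\iota(a)=n\lceil a/n\rceil$ gives the affine Grassmannian. Let $\gamma$ be multiplication by $\varpi^m$. It is homogeneous of slope $m/n$, and its affine Springer fiber is
\[
X=\Fl^\iota_\gamma=\{\Lambda\in\Fl^\iota\mid\gamma\Lambda_a\subset\Lambda_a\text{ for all }a\},
\]
with the reduced structure.

For $\Lambda\in X$, each $\Lambda_a$ is a module over $\C[\![\varpi^m,\varpi^n]\!]$, and this ring contains $K_{\geq2\delta}$. If $v$ is the least valuation of an element of $\Lambda_a$, then $K_{\geq v+2\delta}\subset\Lambda_a\subset K_{\geq v}$. Thus $v\leq\iota(a)\leq v+2\delta$, and
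\begin{equation}\label{eq:bound}
K_{\geq\iota(a)+2\delta}\subset\Lambda_a\subset K_{\geq\iota(a)-2\delta}.
\end{equation}
In particular $X$ is projective.

\begin{defn}
For $a,k\in\Z$ put $V_{a,k}(\Lambda)=\Lambda_a\cap K_{\leq k}$. When $k-a$ is large, \eqref{eq:bound} gives $V_{a,k}(\Lambda)\cong\Lambda_a/K_{\geq k+1}$. These spaces then form a vector bundle $V_{a,k}$ on $X$ of rank $k-\iota(a)+1$, called a \emph{tautological bundle}. We write $R^*\subset H^*(X,\Z)$ for the subring generated by the Chern classes of these bundles.
\end{defn}

\subsection{The affine paving}

To $\Lambda\in\Fl^\iota$ we attach the function
\[
\nu_\Lambda(i)=\max\{a\mid\Lambda_a\text{ contains an element of valuation }i\}.
\]
It satisfies $\nu_\Lambda(i+n)=\nu_\Lambda(i)+n$. The chains with a given function $\nu$ form one orbit of the Iwahori subgroup stabilizing all the $K_{\geq i}$. This orbit contains a unique monomial chain $\Lambda^\nu$, where $\Lambda^\nu_a$ is the closed span of the $\varpi^i$ with $\nu(i)\geq a$.

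Let $\Sigma$ be the set of those functions $\nu$ occurring on $\Fl^\iota$ which satisfy $\nu(i+m)\geq\nu(i)$ for all $i$. Put $C_\nu=\{\Lambda\in X\mid\nu_\Lambda=\nu\}$.

\begin{thm}[\cite{LS,GKM}; see also \cite{Hik}]\label{thm:paving}
The set $C_\nu$ is nonempty if and only if $\nu\in\Sigma$. In that case it is an affine space of dimension
\[
d_\nu=\#\{(i,j)\mid1\leq i\leq n,\ i<j<i+m,\ \nu(j)<\nu(i)\}.
\]
\end{thm}

Hence the classes $[\ol C_\nu]$ form a basis of $H_*(X,\Z)$, and $H^*(X,\Z)$ is the dual lattice. Put
\[
v_{a,k}(\nu)=\#\{i\leq k\mid\nu(i)\geq a\}=\dim V_{a,k}(\Lambda^\nu).
\]
These numbers determine $\nu$. We partially order $\Sigma$ by setting $\nu\leq\nu'$ when $v_{a,k}(\nu)\leq v_{a,k}(\nu')$ for all $a,k$.

\begin{lem}\label{lem:order}
Let $\nu,\nu'\in\Sigma$ and $\Lambda\in\ol C_{\nu'}$. Suppose that $\dim V_{a,k}(\Lambda)\geq v_{a,k}(\nu)$ for all $a,k$. Then $\nu\leq\nu'$. If $\nu=\nu'$, then $\Lambda=\Lambda^\nu$.
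\end{lem}

\begin{proof}
The map $\Lambda_a\to K/K_{\geq k+1}$ has rank $v_{a,k}(\nu_\Lambda)$ and is injective on $V_{a,k}(\Lambda)$. Rank is lower semicontinuous, so
\[
v_{a,k}(\nu)\leq\dim V_{a,k}(\Lambda)\leq v_{a,k}(\nu_\Lambda)\leq v_{a,k}(\nu').
\]
If $\nu=\nu'$, these are equalities. Then $\nu_\Lambda=\nu$, and $V_{\nu(i),i}(\Lambda)$ contains an element of valuation $i$. Such an element is a multiple of $\varpi^i$. Thus $\Lambda^\nu_a\subset\Lambda_a$ for all $a$, and the two lattices have the same index.
\end{proof}

We also need the infinitesimal form of the last assertion. Let $\C[\epsilon]$ be the ring of dual numbers.

\begin{lem}\label{lem:tangent}
Let $\Lambda$ be a $\C[\epsilon]$-point of $C_\nu$ reducing to $\Lambda^\nu$. Suppose that for every $i$, the monomial $\varpi^i$ lifts to an element of $\Lambda_{\nu(i)}\cap K_{\leq i}[\epsilon]$. Then $\Lambda$ is the zero tangent vector.
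\end{lem}

\begin{proof}
As $\Lambda$ is tangent to the Iwahori orbit, we have $\Lambda_a=(1+\epsilon\xi)\Lambda^\nu_a[\epsilon]$ for a $\C(\!(t)\!)$-linear map $\xi$ with $\xi(\varpi^i)\in K_{\geq i+1}$. If $\varpi^i+\epsilon f$ is a lift as in the statement, then $f-\xi(\varpi^i)\in\Lambda^\nu_{\nu(i)}$. This lattice is monomial, and $f$ and $\xi(\varpi^i)$ have no monomial in common. Hence $\xi(\varpi^i)\in\Lambda^\nu_{\nu(i)}$, so $\xi$ preserves every $\Lambda^\nu_a$.
\end{proof}

\section{Equivariant sheaves on the projective plane}\label{sec:sheaves}

Let $S=\C[z,s,w]$ and $\Pbb^2=\operatorname{Proj}S$. Let $G=\mu_n\times\mu_m$ act by scaling $s$ and $w$ respectively. Equivalently, $S$ is graded by $\Xbb=\Z\times\Z/n\times\Z/m$, and $z,s,w$ have degrees
\[
\zeta=(1,0,0),\qquad\sigma=(1,1,0),\qquad\omega=(1,0,1).
\]
An $\Xbb$-graded $S$-module gives a $G$-equivariant sheaf $F$ on $\Pbb^2$, which has twists $F(\lambda)$ for $\lambda\in\Xbb$. We abbreviate $F(a,k)=F(k\zeta-a\sigma)$. Every $\lambda$ has the form $k\zeta-a\sigma+j\omega$ with $0\leq j<m$, uniquely up to replacing $(a,k)$ by $(a+n,k+n)$.

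A one-dimensional sheaf with Hilbert polynomial $\ell x+c$ has multiplicity $\ell$ and slope $c/\ell$. It is \emph{semistable} if it is pure and has no subsheaf of larger slope. This notion ignores the action of $G$.

\subsection{The sheaf of an affine flag}

Identify $V_{a,k}$ with $V_{a+n,k+n}$ through multiplication by $t$, and place it in degree $k\zeta-a\sigma$. Let $\mathbf V$ be the direct sum of these bundles over all such degrees with $k-a$ large. It has three commuting operators
\[
z\colon V_{a,k}\hookrightarrow V_{a,k+1},\qquad s\colon V_{a,k}\hookrightarrow V_{a-1,k},\qquad\gamma\colon V_{a,k}\to V_{a,k+m},
\]
of degrees $\zeta$, $\sigma$ and $m\zeta=m\omega$. Letting $w^m$ act by $\gamma$, we make $\bigoplus_{j=0}^{m-1}w^j\mathbf V$ into an $\Xbb$-graded $S\otimes\Ocal_X$-module. Its graded pieces are locally free. It is finitely generated, since $V_{a,k}=V_{a,k-1}+V_{a+1,k}$ for $k-a\gg0$. It therefore defines a $G$-equivariant coherent sheaf $\Fcal$ on $X\times\Pbb^2$, flat over $X$. We write $F_\Lambda$ for the fiber at $\Lambda$, and $F_\nu$ for the fiber at $\Lambda^\nu$.

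The identity $\gamma^n=t^m$ shows that $\Fcal$ is annihilated by $w^{mn}-s^{mn}$. This equation defines a reduced union of $mn$ lines. Since $m$ and $n$ are coprime, $G$ permutes the lines transitively.

\begin{lem}\label{lem:sections}
Let $B=\C$ or $\C[\epsilon]$, and let $\Lambda$ be a $B$-point of $X$. For all $a,k$ and $0\leq j<m$, there is an identification
\[
H^0\bigl(F_\Lambda(k\zeta-a\sigma+j\omega)\bigr)^G=w^j\bigl(\Lambda_a\cap(K_{\leq k}\otimes B)\bigr),
\]
compatible with reduction modulo $\epsilon$. For $B=\C$ we also have $\chi(F_\Lambda(a,k))^G=k-\iota(a)+1$, where $\chi(-)^G$ is the Euler characteristic of the invariant cohomology.
\end{lem}

\begin{proof}
Both claims hold for $k-a\gg0$ by construction. The Euler characteristic is a quasi-polynomial in $k$, so the second claim holds in general. For the first, note that $z$ and $s$ have no common zero on the support of $F=F_\Lambda$. The Koszul complex
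\[
0\to F(\lambda)\to F(\lambda+N\zeta)\oplus F(\lambda+N\sigma)\to F(\lambda+N\zeta+N\sigma)\to0
\]
is therefore exact. For $N\gg0$, it identifies the invariant sections of $F(\lambda)$ with $w^j$ times the intersection of $V_{a,k+N}$ and $V_{a-N,k}$ inside $V_{a-N,k+N}$.
\end{proof}

\begin{lem}\label{lem:irreducible}
Let $\Lambda\in X$.
\begin{enumerate}
\item The sheaf $F_\Lambda$ is semistable of multiplicity $mn$. Its quotient by any nonzero $G$-stable subsheaf has finite length.
\item Let $F'$ be a semistable $G$-equivariant sheaf with the same Hilbert polynomial. Then $\Ext^2(F_\Lambda,F')=0$, and every nonzero equivariant map $F_\Lambda\to F'$ is an isomorphism. In particular $\End_G(F_\Lambda)=\C$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:sections} and \eqref{eq:bound}, very negative twists of $F_\Lambda$ have no sections. So $F_\Lambda$ is pure. Each $\Z$-degree of its graded module is a sum of $mn$ spaces $w^jV_{a,k}$, so the multiplicity is $mn$. By transitivity of $G$ on the lines, $F_\Lambda$ has generic rank one on each of them, and so does every nonzero $G$-stable subsheaf. The maximal destabilizing subsheaf is $G$-stable. It therefore has a quotient of finite length, and must equal $F_\Lambda$. This proves (1).

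By Serre duality, $\Ext^2(F_\Lambda,F')$ is dual to $\Hom(F',F_\Lambda\otimes\Ocal(-3))$. This vanishes, since the target is semistable of smaller slope. If an equivariant map $F_\Lambda\to F'$ has a nonzero kernel, its image has finite length by (1), and so is zero. An injective map between sheaves with the same Hilbert polynomial is an isomorphism.
\end{proof}

\subsection{A complete family attached to a cell}

A \emph{stable pair} is a semistable one-dimensional sheaf $F$ on $\Pbb^2$ together with a nonzero section which lies in no proper subsheaf of the same slope. A stable pair has no nontrivial automorphism $g$, because $\ker(g-1)$ has the same slope as $F$ and contains the section. We use the following case of Le Potier's construction, in which the stability parameter is small and positive.

\begin{thm}[{\cite{LP}; see also \cite[\S12]{JS} and \cite{Lin}}]\label{thm:pairs}
Stability of pairs is an open condition in flat families. The functor of flat families of stable pairs on $\Pbb^2$ with a fixed Hilbert polynomial is represented by a projective scheme.
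\end{thm}

Fix $k_0\gg0$, and let $r=k_0-\iota(0)+1\geq1$ be the rank of $V_{0,k_0}$.

\begin{prop}\label{prop:family}
Let $\nu\in\Sigma$. There is an irreducible reduced projective variety $Z_\nu$, and a flat family $\Fcal'$ of semistable $G$-equivariant sheaves on $\Pbb^2$ parametrized by $Z_\nu$, with the following properties.
\begin{enumerate}
\item $\dim Z_\nu=mn-d_\nu+r$.
\item $\dim H^0(F'_y(a,k))^G\geq v_{a,k}(\nu)$ for all $y\in Z_\nu$ and all $a,k$.
\item There is an injective morphism $\jmath\colon\Pbb^{r-1}\to Z_\nu$ with $\jmath^*\Fcal'\cong\Ocal(1)\boxtimes F_\nu$. Its image is the set of $y$ such that $F'_y$ is equivariantly isomorphic to $F_\nu$.
\item Suppose that a tangent vector at such a point $y$ induces the trivial equivariant deformation of $F_\nu$. Then it lies in the image of $d\jmath$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $E$ be the direct sum of the spaces $V_{a,k}(\Lambda^\nu)$ over \emph{all} degrees $k\zeta-a\sigma$. It is a free $\C[z,s]$-module on the elements $\varpi^i\in V_{\nu(i),i}(\Lambda^\nu)$, $1\leq i\leq n$. Let $\End(E)_\lambda$ be its space of endomorphisms of degree $\lambda$. Since $\nu(i+m)\geq\nu(i)$, Theorem \ref{thm:paving} gives
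\begin{equation}\label{eq:count}
\dim\End(E)_{m\zeta}-\dim\End(E)_0=\sum_{i=1}^n\bigl(v_{\nu(i),i+m}(\nu)-v_{\nu(i),i}(\nu)\bigr)=mn-d_\nu.
\end{equation}
Let $\widetilde E$ be the sum of equivariant line bundles associated with $E\otimes_{\C[z,s]}S$. For $\phi\in\End(E)_{m\zeta}$, define $F^\phi$ by the exact sequence
\begin{equation}\label{eq:resolution}
0\to\widetilde E(-m\zeta)\xrightarrow{\,w^m-\phi\,}\widetilde E\to F^\phi\to0.
\end{equation}
These sheaves form a flat family, and $F^\gamma=F_\nu$. Line bundles on $\Pbb^2$ have no $H^1$, so
\begin{equation}\label{eq:recover}
H^0(F^\phi(a,k))^G=V_{a,k}(\Lambda^\nu)\qquad\text{for all }a,k,
\end{equation}
with $w^m$ acting by $\phi$. Thus the equivariant sheaf $F^\phi$ recovers $(E,\phi)$.

Put $V=V_{0,k_0}(\Lambda^\nu)$. Let $U\subset\End(E)_{m\zeta}\times V$ be the open set of $(\phi,f)$ such that $(F^\phi(k_0\zeta),f)$ is a stable pair. We claim that $(\gamma,f)\in U$ whenever $f\neq0$. Indeed, the subsheaves of $F_\nu(k_0\zeta)$ which have the same slope and contain $f$ are closed under intersection. The smallest one is $G$-stable. By Lemma \ref{lem:irreducible}(1) it has full multiplicity, so it is the whole sheaf.

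Let $Z_\nu$ be the reduced closure of the image of $U$ in the moduli scheme of Theorem \ref{thm:pairs}. Let $\Fcal'$ be the universal sheaf twisted by $-k_0\zeta$. The group $G$ acts on the moduli scheme and fixes the image of $U$ pointwise, so it acts trivially on $Z_\nu$. As stable pairs have no automorphisms, the universal sheaf over $Z_\nu$ has a unique equivariant structure for which its section is invariant. For the same reason, every isomorphism between equivariant stable pairs with invariant sections is equivariant.

It follows from \eqref{eq:recover} that the fibers of $U\to Z_\nu$ are the orbits of the unit group of $\End(E)_0$. This group acts freely, so \eqref{eq:count} gives (1). Property (2) follows from \eqref{eq:recover} by semicontinuity.

Define $\jmath\colon\Pbb(V)\to Z_\nu$ by $[f]\mapsto(F_\nu(k_0\zeta),f)$. It is injective because $\End_G(F_\nu)=\C$, and the rest of (3) follows from the construction. A tangent vector as in (4) is represented by a pair $(F_\nu(k_0\zeta)[\epsilon],f+\epsilon f')$ with $f'\in V$, which proves (4).
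\end{proof}

\section{A tautological basis of cohomology}\label{sec:dual}

\subsection{The Ext complex}

Fix $\nu\in\Sigma$, and let $p\colon X\times Z_\nu\times\Pbb^2\to X\times Z_\nu$ be the projection. Since both families are flat and $\Pbb^2$ is smooth, the complex
\[
\Kcal=\bigl(Rp_*R\mathcal{H}om(\Fcal,\Fcal')\bigr)^G
\]
is perfect, and its formation commutes with base change. By Lemma \ref{lem:irreducible}(2), its fibers have cohomology only in degrees $0$ and $1$. We may therefore represent it by a map of vector bundles $\Kcal^0\to\Kcal^1$. By the same lemma, the kernel of this map at $(\Lambda,y)$ is one-dimensional if $F_\Lambda\cong F'_y$ equivariantly, and is zero otherwise.

\begin{lem}\label{lem:kunneth}
The class $\Kcal^1-\Kcal^0$ has rank $mn$, and its Chern classes lie in $R^*\otimes H^*(Z_\nu,\Z)$.
\end{lem}

\begin{proof}
Choose $e\gg0$, and let $\mathbb W\subset\Xbb$ be the finite set of degrees whose first coordinate is $e$, $e+1$ or $e+2$. By the projective bundle theorem in equivariant $K$-theory,
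\[
[\Fcal]=\sum_{\lambda\in\mathbb W}B_\lambda\boxtimes\Ocal(-\lambda),\qquad B_\lambda\in K^0(X).
\]
Twist by $\lambda'\in\mathbb W$, push forward to $X$ and take invariants. The left side becomes a tautological bundle. The matrix $\bigl(\chi(\Ocal(\lambda'-\lambda))^G\bigr)_{\lambda,\lambda'\in\mathbb W}$ is unitriangular, so each $B_\lambda$ is an integer combination of tautological bundles. Now
\[
[\Kcal]=\sum_{\lambda\in\mathbb W}B_\lambda^\vee\boxtimes R\Gamma(\Pbb^2,\Fcal'(\lambda))^G.
\]
This proves the claim on Chern classes. It also shows that the rank is constant, so we may compute it at a point where both sheaves equal $F_\nu$. By \eqref{eq:resolution} and Lemma \ref{lem:sections}, the rank of $\Kcal^1-\Kcal^0$ is
\[
\sum_{i=1}^n\bigl(\chi(F_\nu(\nu(i),i+m))^G-\chi(F_\nu(\nu(i),i))^G\bigr)=mn.\qedhere
\]
\end{proof}

Put
\[
h=c_1\bigl(R\Gamma(\Pbb^2,\Fcal'(\zeta))^G\bigr)-c_1\bigl(R\Gamma(\Pbb^2,\Fcal')^G\bigr)\in H^2(Z_\nu,\Z).
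\]
The ranks of these two complexes differ by one. By Proposition \ref{prop:family}(3), $\jmath^*h$ is therefore the hyperplane class of $\Pbb^{r-1}$.

\begin{defn}
The class attached to $\nu$ is the slant product
\[
\alpha_\nu=\int_{Z_\nu}c_{mn+1}(\Kcal^1-\Kcal^0)\,h^{r-1}\in H^*(X,\Z).
\]
\end{defn}

By Lemma \ref{lem:kunneth} we have $\alpha_\nu\in R^*$. By Proposition \ref{prop:family}(1), its degree is $2d_\nu$.

\subsection{Pairing with the cells}

\begin{prop}\label{prop:pairing}
For $\nu,\nu'\in\Sigma$ we have $\langle\alpha_\nu,[\ol C_{\nu'}]\rangle=0$ unless $\nu\leq\nu'$. Moreover, $\langle\alpha_\nu,[\ol C_\nu]\rangle=1$.
\end{prop}

\begin{proof}
Put $Y=\ol C_{\nu'}\times Z_\nu$. Suppose that $\Kcal^0\to\Kcal^1$ has a kernel at $(\Lambda,y)\in Y$, so that $F_\Lambda\cong F'_y$. Lemma \ref{lem:sections} and Proposition \ref{prop:family}(2) give $\dim V_{a,k}(\Lambda)\geq v_{a,k}(\nu)$ for all $a,k$. Hence $\nu\leq\nu'$ by Lemma \ref{lem:order}. If $\nu\not\leq\nu'$, it follows that $\Kcal^1-\Kcal^0$ is represented on $Y$ by a vector bundle of rank $mn$. Its Chern class $c_{mn+1}$ then vanishes, which proves the first claim.

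Now let $\nu'=\nu$, so that $Y$ is irreducible of dimension $mn+r$. Let $q\colon\Pbb(\Kcal^0)\to Y$ be the bundle of lines. Let $\Dcal\subset\Pbb(\Kcal^0)$ be the zero scheme of the induced section of $q^*\Kcal^1\otimes\Ocal(1)$. Its expected dimension is $r-1$, and
\begin{equation}\label{eq:porteous}
q_*\bigl(c_{\mathrm{top}}(q^*\Kcal^1\otimes\Ocal(1))\cap[\Pbb(\Kcal^0)]\bigr)=c_{mn+1}(\Kcal^1-\Kcal^0)\cap[Y].
\end{equation}
By Lemma \ref{lem:order} and Proposition \ref{prop:family}(3), $q$ maps $\Dcal$ bijectively onto $\{\Lambda^\nu\}\times\jmath(\Pbb^{r-1})$. Thus $\Dcal$ is irreducible of the expected dimension.

We claim that $\Dcal$ is reduced. A tangent vector to $\Dcal$ is a $\C[\epsilon]$-point $(\Lambda,y)$ of $Y$, together with an equivariant map $F_\Lambda\to F'_y$ which is nonzero modulo $\epsilon$, taken up to a unit. By flatness this map is an isomorphism. It is unique up to a unit, because $\End_G(F_\nu)=\C$.

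Let $y_0$ be the closed point of $y$, and fix $i$. By Proposition \ref{prop:family}(2), the function $\dim H^0(F'(\nu(i),i))^G$ on $Z_\nu$ attains its minimum at $y_0$. It is therefore constant near $y_0$. Since $Z_\nu$ is reduced, every invariant section of $F'_{y_0}(\nu(i),i)$ extends to a neighborhood of $y_0$, and in particular lifts to $F'_y(\nu(i),i)$. We transport this statement to $F_\Lambda$ and apply Lemma \ref{lem:sections}. It follows that $\varpi^i$ lifts to $\Lambda_{\nu(i)}\cap K_{\leq i}[\epsilon]$. As $C_\nu$ is open in $\ol C_\nu$, Lemma \ref{lem:tangent} shows that $\Lambda$ is the zero tangent vector. Hence $F'_y$ is the trivial deformation, and $y$ lies in the image of $d\jmath$ by Proposition \ref{prop:family}(4). The tangent spaces of $\Dcal$ thus have dimension at most $r-1$, which proves the claim.

When a zero scheme has the expected dimension, each component occurs in the localized top Chern class with a multiplicity between $1$ and its length \cite[Propositions 7.1 and 14.1]{Ful}. So \eqref{eq:porteous} equals the class of $\{\Lambda^\nu\}\times\jmath(\Pbb^{r-1})$. The injective morphism $\jmath$ is birational onto its image, and we obtain
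\[
\langle\alpha_\nu,[\ol C_\nu]\rangle=\int_{\Pbb^{r-1}}\jmath^*h^{r-1}=1.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:generation}
The classes $\alpha_\nu$, $\nu\in\Sigma$, form a $\Z$-basis of $H^*(\Fl^\iota_\gamma,\Z)$. Consequently this ring is generated by the Chern classes of the tautological bundles, and $H^*(\Fl^\iota,\Z)\to H^*(\Fl^\iota_\gamma,\Z)$ is surjective.
\end{thm}

\begin{proof}
By Proposition \ref{prop:pairing}, the matrix pairing the $\alpha_\nu$ with the basis $[\ol C_{\nu'}]$ is unitriangular. So the $\alpha_\nu$ form a basis, and $R^*=H^*(X,\Z)$. On each Schubert variety of $\Fl^\iota$, the bundle $\Lambda_a/K_{\geq k+1}$ is defined for $k\gg0$, and its Chern classes do not depend on $k$. They therefore define classes on $\Fl^\iota$, which restrict to the generators of $R^*$.
\end{proof}

\part{Algebraic side}

From now on $\iota(a)=a$, we write $\Fl_\gamma=X$, and cohomology has complex coefficients. Let $\fh\subset\C^n$ be the hyperplane $\sum x_a=0$, so that $A=\C[\fh]$. The ideal $\fa$ is generated by the power sums $p_k=\sum_ax_a^k$, $k\geq2$. We put $\fa^r=A$ for $r\leq0$. A subscript $d$ on a graded subspace or quotient of $A$ denotes its part of polynomial degree $d$.

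\section{Equivariant cohomology and its filtrations}\label{sec:equivariant}

\subsection{Localization}

Let $\Gm$ act on $K$ by scaling $\varpi$, and let $\varepsilon\in H^2_{\Gm}(\mathrm{pt})$ be the weight of $\varpi$. The fixed points in $\Fl_\gamma$ are the chains $\Lambda^\nu$. Each $\nu$ is now a bijection of $\Z$, and we put $u=\nu^{-1}$. The bijections $u$ which occur are those satisfying
\begin{equation}\label{eq:fixed}
u(a+n)=u(a)+n,\qquad\sum_{a=1}^n(u(a)-a)=0,\qquad u^{-1}(i+m)>u^{-1}(i)
\end{equation}
for all $a$ and $i$. The line $\Lambda^\nu_a/\Lambda^\nu_{a+1}$ is spanned by $\varpi^{u(a)}$. Define
\[
x_a=c_1^{\Gm}(\Lambda_a/\Lambda_{a+1})-\tfrac{n+1}2\,\varepsilon,\qquad1\leq a\leq n.
\]
By Theorem \ref{thm:paving}, $H^*_{\Gm}(\Fl_\gamma)$ is free over $\C[\varepsilon]$. It therefore embeds in the equivariant cohomology of the fixed locus. The localization theorem identifies
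\[
\mathbf H:=H^*_{\Gm}(\Fl_\gamma)/(\varepsilon-1)=A/I,
\]
where $I$ is the ideal of the finite set
\[
\Omega=\bigl\{\bigl(u(a)-\tfrac{n+1}2\bigr)_{a=1}^n\ \big|\ u\text{ satisfies \eqref{eq:fixed}}\bigr\}\subset\fh.
\]

\subsection{The filtration by cohomological degree}

Let $D_j\mathbf H$ be the image of $H^{2j}_{\Gm}(\Fl_\gamma)$ in $\mathbf H$. This is an increasing multiplicative filtration, and $\gr^D\mathbf H=H^*(\Fl_\gamma)$. We define a filtration of $A$ by graded subspaces:
\begin{equation}\label{eq:DA}
D_jA=\bigoplus_d(\fa^{d-j})_d=\operatorname{span}\Bigl\{x^\alpha\prod_{k\geq2}p_k^{\beta_k}\ \Big|\ |\alpha|+\sum_k(k-1)\beta_k\leq j\Bigr\}.
\end{equation}

\begin{prop}\label{prop:degree}
The subspace $D_j\mathbf H$ is the image of $D_jA$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:generation} and the graded Nakayama lemma, the $\C[\varepsilon]$-algebra $H^*_{\Gm}(\Fl_\gamma)$ is generated by the equivariant Chern characters of the tautological bundles. In equivariant $K$-theory, any two of these bundles differ by characters of $\Gm$ and twists of the line bundles $\Lambda_a/\Lambda_{a+1}$, $1\leq a\leq n$. So it suffices to take the $x_a$ and the components of $\ch(V_{1,k})$ for one large $k$. Restriction to the fixed points gives
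\[
\ch(V_{1,k})=\frac{e^{(n+1)\varepsilon/2}}{1-e^{n\varepsilon}}\sum_{a=1}^ne^{x_a}-\frac{e^{(k+1)\varepsilon}}{1-e^{\varepsilon}}.
\]
For $j\geq1$, the component $\ch_j(V_{1,k})$ is thus the sum of $-p_{j+1}/((j+1)!\,n\varepsilon)$ and a polynomial in $\varepsilon,x_1,\dots,x_n$. Hence the algebra is generated by $\varepsilon$ and the $x_a$, of degree $2$, and by the classes $p_{j+1}/\varepsilon$, of degree $2j$. Setting $\varepsilon=1$ gives \eqref{eq:DA}.
\end{proof}

\subsection{The perverse filtration}

The algebra $\Hrm_{m/n}$ acts on $A$ through multiplication, the group $S_n$, and the Dunkl operators. We normalize the latter as
\begin{equation}\label{eq:dunkl}
y_i=\partial_{\eta_i}-m\sum_{j\neq i}\frac{1-s_{ij}}{x_i-x_j},\qquad\eta_i=ne_i-(1,\dots,1)\in\fh.
\end{equation}
The unique simple quotient of $A$ is $\Lrm=\Lrm_{m/n}$. Oblomkov and Yun define the perverse filtration by realizing $\Fl_\gamma$ as a Hitchin fiber. We need only the following properties of it.

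\begin{thm}[\cite{OY1}]\label{thm:oy}
The perverse filtration $P$ is an increasing filtration of $H^*_{\Gm}(\Fl_\gamma)$ by graded $\C[\varepsilon]$-direct summands. It satisfies $P_{-1}=0$, $1\in P_0$ and $x_aP_d\subset P_{d+1}$. The resulting action of $A$ on $\gr^P\mathbf H$ extends to an action of $\Hrm_{m/n}$, and $f\mapsto f\cdot1$ induces an isomorphism $\Lrm\cong\gr^P\mathbf H$.
\end{thm}

Since $1$ generates $\gr^P\mathbf H$ over $A$, induction on $d$ shows that
\begin{equation}\label{eq:PC}
P_d\mathbf H\text{ is the image of }A_{\leq d}.
\end{equation}
The filtration $D$ induces a filtration of each $\Lrm_d=\gr^P_d\mathbf H$, namely
\[
D_j\Lrm_d=\bigl((D_j\mathbf H\cap P_d\mathbf H)+P_{d-1}\mathbf H\bigr)/P_{d-1}\mathbf H.
\]

\section{An Euler operator}\label{sec:euler}

The ideal $I$ is not homogeneous, so it is not preserved by the grading operator of $A$. We now correct this operator by terms of lower degree. The construction is modeled on the passage from trigonometric to rational Cherednik algebras by logarithms of translations; see \cite{Che}. We check directly everything that is needed.

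\subsection{Difference-reflection operators}

For $1\leq i<n$, put $s_i=s_{i,i+1}$ and $\partial_i=(x_i-x_{i+1})^{-1}(1-s_i)$. Define operators on $A$ by
\[
T_i=s_i-m\partial_i,\qquad(\pi f)(x_1,\dots,x_n)=f(x_2-1,\dots,x_n-1,x_1+n-1),
\]
and for $1\leq i\leq n$ put
\[
Y_i=T_{i-1}\cdots T_1\,\pi\,T_{n-1}\cdots T_i.
\]
If each $T_j$ is replaced by $s_j$, then $Y_i$ becomes the translation $(\tau_if)(x)=f(x+\eta_i)$.

\begin{lem}\label{lem:operators}
The operators $T_i$, $\pi$ and $Y_i$ preserve $I$. For $f\in A_d$ we have $Y_if\equiv f+y_if$ modulo $A_{\leq d-2}$.
\end{lem}

\begin{proof}
Replacing $u$ by $a\mapsto u(a+1)-1$ preserves \eqref{eq:fixed}, so $\pi$ preserves $I$. At a point $x\in\Omega$ we have $x_i\neq x_{i+1}$, and
\[
(T_if)(x)=\frac m{x_{i+1}-x_i}\,f(x)+\Bigl(1-\frac m{x_{i+1}-x_i}\Bigr)f(s_ix).
\]
Exchanging the positions $i$ and $i+1$ of $u$, periodically, violates \eqref{eq:fixed} only if $u(i+1)=u(i)+m$. In that case the second coefficient vanishes. So $T_i$ preserves $I$, and hence so does $Y_i$.

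We now expand $Y_i$ up to terms lowering the degree by at least two. The translation contributes $1+\partial_{\eta_i}$. For $j\geq i$, write $T_j=s_j(1-m\partial_j)$. Conjugating $\partial_j$ by $s_i\cdots s_{j-1}$ gives the contribution $-m(x_i-x_{j+1})^{-1}(1-s_{i,j+1})$. For $j<i$, write $T_j=(1+m\partial_j)s_j$. Conjugating by $s_{i-1}\cdots s_{j+1}$ gives $-m(x_i-x_j)^{-1}(1-s_{ij})$. By \eqref{eq:dunkl}, the total is $1+y_i$.
\end{proof}

In particular $Y_i-1$ lowers the degree. The series $\log Y_i=-\sum_{k\geq1}(1-Y_i)^k/k$ is therefore a well-defined operator on $A$. It preserves $I$, and its leading term is $y_i$.

\begin{lem}\label{lem:Dstable}
The operators $T_i$ and $\sum_ix_i\log Y_i$ preserve each $D_jA$.
\end{lem}

\begin{proof}
By Chevalley's theorem, $A$ is a graded free module over $\C[p_2,\dots,p_n]$. Hence
\[
\gr^DA=(A/\fa)\otimes\C[b_2,\dots,b_n],
\]
where $b_k$ is the class of $p_k$ in $\gr^D_{k-1}A$. The operator $\partial_i$ is linear over symmetric polynomials and lowers the degree by one. So it maps $D_jA$ into $D_{j-1}A$. Thus $T_i$ preserves $D$ and acts on $\gr^DA$ as $s_i$.

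Next, $\tau_i(x_a)-x_a$ is a constant, and
\[
\tau_i(p_k)\equiv p_k+knx_i^{k-1}-kp_{k-1}\equiv p_k+knx_i^{k-1}\pmod{D_{k-2}A}.
\]
So $\tau_i$ preserves $D$, and acts on $\gr^DA$ as the exponential of the derivation
\[
\Delta_i=n\sum_{k=2}^nk\,x_i^{k-1}\frac{\partial}{\partial b_k}.
\]
It follows that $\pi=\tau_1s_1\cdots s_{n-1}$ and $Y_i$ preserve $D$, and that $\log Y_i$ acts on $\gr^DA$ as $\Delta_i$. The operator $\sum_ix_i\log Y_i$ therefore maps $D_jA$ into $D_{j+1}A$. The induced map $\gr^D_jA\to\gr^D_{j+1}A$ is
\[
\sum_ix_i\Delta_i=n\sum_{k=2}^nk\Bigl(\sum_ix_i^k\Bigr)\frac{\partial}{\partial b_k}.
\]
This is zero, because $\sum_ix_i^k=0$ in $A/\fa$.
\end{proof}

\subsection{Splitting the polynomial degree}

\begin{prop}\label{prop:euler}
There is a linear operator $\theta$ on $A$ which preserves $I$ and every $D_jA$, and satisfies $\theta f\equiv d\cdot f$ modulo $A_{\leq d-1}$ for all $f\in A_d$.
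\end{prop}

\begin{proof}
For $i<j$, write $s_{ij}$ as a product of simple reflections, and let $T_{ij}$ be the corresponding product of the operators $T_k$. Its leading term is $s_{ij}$. Put
\[
\theta=\frac1n\Bigl(\sum_ix_i\log Y_i+m\sum_{i<j}(1-T_{ij})\Bigr).
\]
It preserves $I$ and $D_jA$ by Lemmas \ref{lem:operators} and \ref{lem:Dstable}. For $f\in A_d$, formula \eqref{eq:dunkl} gives
\[
\sum_ix_iy_if=nd\cdot f-m\sum_{i<j}(1-s_{ij})f.
\]
Hence the part of $\theta f$ of degree $d$ is $d\cdot f$.
\end{proof}

\section{Comparison of the filtrations}\label{sec:comparison}

\begin{thm}\label{thm:comparison}
For all $j$ and $d$, we have $D_j\Lrm_d=(\fa^{d-j}\Lrm)_d$.
\end{thm}

\begin{proof}
The inclusion $\supset$ follows from Proposition \ref{prop:degree} and \eqref{eq:PC}.

For the converse, let $A^{(e)}$ be the eigenspace of $\theta$ with eigenvalue $e$. By Proposition \ref{prop:euler}, $A_{\leq d}=\bigoplus_{e\leq d}A^{(e)}$. The operator $\theta$ descends to $\mathbf H$. By \eqref{eq:PC}, $P_d\mathbf H$ is the sum of its eigenspaces with eigenvalues at most $d$.

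Let $\xi\in D_j\mathbf H\cap P_d\mathbf H$. By Proposition \ref{prop:degree}, we may lift $\xi$ to some $f\in D_jA$. Write $f=\sum_ef^{(e)}$ with $f^{(e)}\in A^{(e)}$. Since $\theta$ preserves $D_jA$, each $f^{(e)}$ lies in $D_jA$. Since $\xi\in P_d\mathbf H$, the components with $e>d$ lie in $I$. So $\xi$ and $f^{(d)}$ have the same class in $\Lrm_d$, namely the class of the homogeneous part of $f^{(d)}$ of degree $d$. By \eqref{eq:DA}, this homogeneous part lies in $\fa^{d-j}$.
\end{proof}

The filtrations of \cite{GORS} are obtained from the two sides of Theorem \ref{thm:comparison} by the same operations. One takes orthogonal complements for the contravariant form on $\Lrm$, and reindexes using the Euler weight $d-\delta$:
\[
F^{\mathrm{alg}}_i\Lrm=\Bigl(\sum_{2r-(d-\delta)>i}(\fa^r\Lrm)_d\Bigr)^\perp,\qquad
F^{\mathrm{geom}}_i\Lrm=\Bigl(\sum_{2(d-j)-(d-\delta)>i}D_j\Lrm_d\Bigr)^\perp.
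\]
On the geometric side, taking complements amounts to passing from cohomology to homology. Theorem \ref{thm:comparison} compares the subspaces before these operations, so the conclusion does not depend on the indexing convention.

\begin{cor}\label{cor:gors}
The geometric, algebraic, inductive and Hodge filtrations on $\Lrm_{m/n}$ coincide.
\end{cor}

\begin{proof}
Theorem \ref{thm:comparison} gives $F^{\mathrm{geom}}=F^{\mathrm{alg}}$. By \cite{Ma1,Ma2}, the algebraic filtration equals the inductive filtration and, after reindexing, the Hodge filtration coming from the cuspidal character $D$-module.
\end{proof}

\begin{cor}\label{cor:ring}
The perverse filtration on $H^*(\Fl_\gamma)$ is multiplicative, and there is an isomorphism of rings
\[
\gr^PH^*(\Fl_\gamma)\cong\bigoplus_{r\geq0}\fa^r\Lrm/\fa^{r+1}\Lrm,\qquad
\gr^P_dH^{2j}(\Fl_\gamma)\cong\bigl(\fa^{d-j}\Lrm/\fa^{d-j+1}\Lrm\bigr)_d.
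\]
\end{cor}

\begin{proof}
The steps of $P$ are graded direct summands of $H^*_{\Gm}(\Fl_\gamma)$. So their reductions modulo $\varepsilon$ form the filtration that $P_\bullet\mathbf H$ induces on $\gr^D\mathbf H=H^*(\Fl_\gamma)$. The filtration $D$ on $\mathbf H$ is multiplicative, and so is $P$, by \eqref{eq:PC}. Hence
\[
\gr^P\gr^D\mathbf H\cong\gr^D\gr^P\mathbf H=\gr^D\Lrm
\]
as bigraded rings. Now apply Theorem \ref{thm:comparison}.
\end{proof}

\begin{ex}
Let $n=2$ and $m=2k+1$. Then $\Lrm=\C[x]/(x^{2k+1})$ and $\fa=(x^2)$. The monomial $x^d$ gives a class of perverse degree $d$ and cohomological degree $2\lceil d/2\rceil$. So the even Betti numbers of $\Fl_\gamma$ are $1,2,\dots,2$, with $k$ entries equal to $2$, in agreement with Theorem \ref{thm:paving}.
\end{ex}

\end{document}
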